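\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{{\cal L}}
\newcommand{\ord}{\mathrm{ord}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\smin}{s_{\min}}

\begin{document}
\title{Condition numbers of random Toeplitz and Hankel matrices with discrete entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The smallest singular value of square Toeplitz and Hankel matrices with independent random diagonals is studied.
It is shown that these matrices have polynomial condition number for every bounded, non-constant, real entry distribution, in particular for random signs:
for each $\varepsilon>0$ there is a $C$ such that the condition number of the $n\times n$ matrix is at most $n^C$ with probability at least $1-\varepsilon$, for all large $n$.
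The same holds after adding any deterministic Toeplitz or Hankel matrix of polynomial size.
Matrices with a bounded number of extra rows are treated first, with an explicit exponent.
The extra rows are then removed by a drift argument for lattices over a field of Laurent series.
\end{abstract}

\section{Introduction}
The condition number of a matrix decides how many digits are lost when a linear system is solved.
For matrices with independent entries it is polynomial in the dimension with high probability, also when the entries are random signs~\cite{rudelson,taovu,rv}, and also after a deterministic shift~\cite{taovu2}.
The proofs expose one row at a time and use its independence from the other rows.

Linear systems in deconvolution, system identification and Pad\'e approximation have Toeplitz or Hankel structure.
Such a matrix has only $2n-1$ free entries, and neighbouring rows share all but one of their entries.
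The spectral theory of random matrices of this kind was proposed in~\cite{bai}.
Limit eigenvalue distributions for the symmetric models were found in~\cite{bdj,hm}, and the largest eigenvalue was studied in~\cite{meckes,senvirag}.
Less is known about the smallest singular value.
Circulant matrices are an exception, since their eigenvalues are explicit~\cite{meckes2}.
The closest earlier works are~\cite{psz}, on inverses of Gaussian circulant and Toeplitz matrices, and~\cite{manrique}.
The latter bounds the condition number of a random Toeplitz matrix in terms of an auxiliary matrix, which is conjectured there to be well conditioned.
We know of no published polynomial bound for square Toeplitz or Hankel matrices with discrete entries.
The result of this paper can be summarized as follows:

{\em A square Toeplitz or Hankel matrix of polynomial size becomes polynomially well conditioned, with probability as close to one as we wish, when independent random signs are added to its $2n-1$ free entries.}

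Think of a vector which is almost annihilated by a Hankel matrix as a polynomial, and count how many of its leading coefficients are very small.
Three ranges need different arguments:
\begin{description}
\item[1)] More than a power of $\log\log n$. We may then filter the entries, and we show that the filtered sequence contains a Gaussian component.
\item[2)] Fewer, but more than a large constant. We attach a distance to pairs of entry sequences, and count the sequences compatible with its triangle inequality.
\item[3)] A bounded number. The problem then becomes algebraic in the limit. We adapt the exponential drift method of Benoist and Quint~\cite{bq}, which was developed for random walks by triangular matrices in~\cite{sw}.
\end{description}

Section~\ref{sec:back} fixes notation and proves the identities behind 1) and 2).
The results are stated in Section~\ref{sec:main}, and their limitations are discussed in Section~\ref{sec:concl}.
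The proofs are in the appendices.

\section{Background essentials}\label{sec:back}
We write $\smin$ for the smallest singular value.
For a sequence $a=(a_0,\dots,a_{2n-2})$, extended by zeros, let ${\bf H}_m=(a_{i+j})_{0\le i,j<m}$.
Reversing the rows of a Toeplitz matrix gives a Hankel matrix with the same singular values, so only ${\bf H}_n$ needs to be considered.

\begin{definition}
Let $0<\theta\le 1/2$ and $A\ge1$. A random sequence $a$ is $(\theta,A)$-admissible if the $a_l$ are independent, $|a_l|\le n^A$, and each $a_l$ takes exactly two complex values.
Each value must have probability at least $\theta$, and their difference must be real with modulus in $[\theta,1/\theta]$.
\end{definition}

Let $\cL_a$ be the linear functional on polynomials with $\cL_a(z^l)=a_l$.
The coefficients of a Laurent series $Q$ are denoted $Q_j$, its part with $j\ge0$ is $[Q]_+$, and
$\|Q\|_\sigma=\sum_j|Q_j|e^{-\sigma j}$.

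\begin{definition}
Given $d$ and $r$, a polynomial $v$ is $\epsilon$-null for $a$ if $\deg v<d$, $\sum_j|v_j|=1$, and $|\cL_a(z^jv)|\le\epsilon$ for $0\le j<r$.
The least $\epsilon$ for which such a $v$ exists is denoted $\rho(d,r)$, with $\rho(d,r)=\infty$ for $d\le0$.
\end{definition}

Note that $\rho(d,r)$ is non-increasing in $d$.
The {\em reversal} of $v$ is $P(t)=t^{d-1}v(1/t)$, and the entry $a_l$ is said to have {\em depth} $2d-2-l$.
Depths may be negative.

\begin{lemma}\label{lem:pair}
Let $d+s\le r\le n$. Let $v_a,v_b,v_c$ be $\epsilon$-null for sequences $a,b,c$, with reversals $P_a,P_b,P_c$. Put
\[
\phi_{ab}=\sum_l(a_l-b_l)t^{l-2d+2},\qquad D_{ab}=[\phi_{ab}P_aP_b]_+ .
\]
Then
\begin{align}
|(D_{ab})_i|&\le2\epsilon &&(0\le i\le s),\label{window}\\
|(D_{ab}P_c+D_{bc}P_a+D_{ca}P_b)_i|&\le6\epsilon &&(i\ge0).\label{cocycle}
\end{align}
\end{lemma}
\begin{IEEEproof}
We have $(D_{ab})_i=\cL_a(z^iv_av_b)-\cL_b(z^iv_av_b)$.
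For $i\le s$ the polynomials $z^iv_a$ and $z^iv_b$ have degree less than $r$, which gives (\ref{window}).
Let $R_a=\sum_{i\ge0}\cL_a(z^{d-1+i}v_a)t^i$.
Then $(R_aP_b)_i$ differs from $\cL_a(z^iv_av_b)$ by at most $\epsilon$, since the missing terms involve $\cL_a(z^jv_a)$ with $j<d-1$.
So $D_{ab}$ is within $2\epsilon$ of $R_aP_b-R_bP_a$ in each coefficient. For the latter series the cyclic sum in (\ref{cocycle}) vanishes.
\end{IEEEproof}

\section{Statement of main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\xi$ be a bounded, non-constant, real random variable, and let $A\ge1$, $\varepsilon>0$.
There are $C$ and $n_0$, depending only on $A$, $\varepsilon$ and the law of $\xi$, such that the following holds for $n\ge n_0$.
Let $\xi_l$, $|l|<n$, be independent copies of $\xi$, and let $b_l$ be complex numbers with $|b_l|\le n^A$.
Then ${\bf T}_n=(b_{i-j}+\xi_{i-j})_{0\le i,j<n}$ satisfies
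\[
\PP\left(\smin({\bf T}_n)\le n^{-C}\right)\le\varepsilon .
\]
The same holds for Hankel matrices.
\end{theorem}

Since $\|{\bf T}_n\|\le n^{A+2}$ for large $n$, the condition number is at most $n^{C+A+2}$ with probability at least $1-\varepsilon$.
The theorem applies to ${\bf T}_n-z{\bf I}$ and, after rescaling, to noise of polynomially small amplitude.
It is deduced in Appendix~\ref{app:red} from the following version.

\begin{theorem}\label{thm:adm}
For all $\theta,A,\varepsilon$ there are $C,n_0$ such that $\PP(\smin({\bf H}_n)\le n^{-C})\le\varepsilon$ for every $(\theta,A)$-admissible sequence with $n\ge n_0$.
\end{theorem}

Theorem~\ref{thm:adm} is proved in Appendix~\ref{app:drift}. The results it rests on are stated next. From now on the sequence $a$ is $(\theta,A)$-admissible.

\subsection{Null polynomials with large leading part}
Let ${\cal B}={\cal B}(d,r,m,\eta)$ be the event that there is an $\eta^7$-null polynomial whose reversal satisfies $\sum_{i<m}|P_i|\ge\eta$.
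The next two lemmas handle the ranges 1) and 2). In both we assume $d+s\le r\le n$.

\begin{lemma}\label{lem:slow}
Let $m\ge m_0(\theta)$, $s=\lceil(\log m)^{70}\rceil$, $\eta\le m^{-40}$ and $\eta^{s/m}\ge1/2$. Then $\PP({\cal B})\le1/m$.
\end{lemma}

\begin{lemma}\label{lem:steep}
Let $s\ge s_0(\theta)$, $m\ge m_0(\theta,s)$ and $\log(1/\eta)\ge m^{20}$. Then $\PP({\cal B})\le2/\sqrt s$.
\end{lemma}

The proofs are in Appendices~\ref{app:slow} and~\ref{app:steep}.
It is essential that the bound in Lemma~\ref{lem:steep} does not grow with $m$.
Each use of these lemmas multiplies the final exponent by a constant, so they can only be used a bounded number of times.

\subsection{A bounded number of extra rows}

\begin{theorem}\label{thm:tall}
For $s\ge s_0(\theta)$, $n\ge n_0(\theta,A,s)$ and all $r\le n$,
\[
\PP\left(\rho(r-s,r)\le n^{-448(A+40)}\right)\le 3/\sqrt s .
\]
\end{theorem}

This follows from the two lemmas, as shown in Appendix~\ref{app:red}.

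\section{Conclusion and further directions}\label{sec:concl}
We have shown that no smoothness of the entry distribution is needed for random Toeplitz and Hankel matrices to have polynomial condition number.

The exponent in Theorem~\ref{thm:main} depends on $\varepsilon$, and the limit argument in Appendix~\ref{app:drift} gives no value for it.
We have not shown that one exponent works with probability tending to one, as it does in Theorem~\ref{thm:tall} when $s\to\infty$.
Symmetric Toeplitz matrices, in which each random variable occupies two diagonals, and unbounded entries are not covered either.

\appendices

\section{The proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:tall}}\label{app:red}

\subsection{The proof of Theorem~\ref{thm:main}}
Choose $y$ and $\gamma>0$ such that $\PP(\xi\le y-\gamma)$ and $\PP(\xi\ge y+\gamma)$ are both at least $2\gamma$.
Write $\xi=Q(U)$, with $Q$ the quantile function and $U$ uniform on $(0,1)$, and let $u_0=\PP(\xi\le y)$.
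Using affine bijections, pair the points of $(0,\gamma)$ with those of $(u_0,1-\gamma)$, and the points of $(1-\gamma,1)$ with those of $(\gamma,u_0)$.
Given the pair containing $U$, the variable $\xi$ takes two values at distance at least $\gamma$, each with probability at least $\gamma$.
Conditioning in this way on every entry gives a $(\theta,A+1)$-admissible sequence, with $\theta$ depending only on the law of $\xi$.
Now apply Theorem~\ref{thm:adm}.

\subsection{The proof of Theorem~\ref{thm:tall}}
Let $\eta\le1/2$. Suppose $\rho(d,r)\le\eta^7$ and ${\cal B}(d,r,m,\eta)$ fails.
Deleting the $m$ leading coefficients of a null polynomial and renormalizing gives $\rho(d-m,r)\le4n^A\eta$. Hence, for $d\le r$,
\begin{equation}\label{cut}
\PP(\rho(d,r)\le\eta^7)\le\PP({\cal B}(d,r,m,\eta))+\PP(\rho(r-m,r)\le4n^A\eta).
\end{equation}
Put $\eta_j=n^{-8^j(A+40)}$, so that $4n^A\eta_{j+1}\le\eta_j^7$.
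Put $m_1=\lceil(\log n)^{70}\rceil$ and $m_2=\lceil(\log m_1)^{70}\rceil$.
Apply (\ref{cut}) with $(d,m,\eta)$ equal to
\[
(r-s,m_2,\eta_2),\qquad(r-m_2,m_1,\eta_1),\qquad(r-m_1,n,\eta_0)
\]
in turn. For large $n$, Lemma~\ref{lem:steep} applies to the first triple and Lemma~\ref{lem:slow} to the other two.
Since $\rho(r-n,r)=\infty$, we get $\PP(\rho(r-s,r)\le\eta_2^7)\le2/\sqrt s+1/m_1+1/n$.

\section{The proof of Lemma~\ref{lem:slow}}\label{app:slow}

\subsection{A smoothing lemma}
The next lemma says that a sum of discrete random vectors is nearly invariant under small translations if each vector is well predicted by its predecessors.
Its proof combines Lindeberg replacement with the splitting of a measure, as in~\cite{nummelin}. The positive semidefinite order is denoted $\preceq$.

\begin{lemma}\label{lem:smooth}
Let $\xi_1,\dots,\xi_M$ be independent and real, with mean $0$, variance $1$ and $|\xi_l|\le B$.
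Let $R\ge R_0(B)$ be an integer, $T=2R^{31}$ and $\delta>0$.
Let $y_l$ be real vectors, with $y_l=0$ for $l\le0$, such that
\begin{equation}\label{lev}
y_ly_l^{\top}\preceq R^{-26}\Big(\delta^2{\bf I}+\sum_{l-T\le k<l}y_ky_k^{\top}\Big),\qquad1\le l\le M.
\end{equation}
Let $Y=\delta\sqrt M\,g+\sum_l\xi_ly_l$, with $g$ an independent standard Gaussian vector.
Then $Y$ and $Y+\tau y_l$ have total variation distance at most $|\tau|+4Me^{-R}$, for all $l$ and all real $\tau$.
\end{lemma}
\begin{IEEEproof}
Let $\kappa=R^{-12}$ and let $g_0$ be a standard Gaussian scalar.
On $|x|\le R$, the densities of $g_0+\kappa\xi_l$ and of $N(0,1+\kappa^2)$ both equal the standard Gaussian density times
$1+\kappa^2(x^2-1)/2+O_B(R^{-33})$.
Their ratio there is thus at least $1-1/T$. So, up to a total variation error $e^{-R}$, the law of $g_0+\kappa\xi_l$ is
\begin{equation}\label{split}
(1-1/T)\,N(0,1+\kappa^2)+(1/T)\,\nu_l
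\end{equation}
for some probability measure $\nu_l$. We say that step $l$ fails if the second component is chosen.

Suppose that the sum after $l-1$ steps is conditionally Gaussian, with covariance $C_{l-1}\succeq\kappa^{-2}y_ly_l^{\top}$.
Split off $g_0y_l/\kappa$, add $\xi_ly_l$, and use (\ref{split}), conditioning on the value drawn from $\nu_l$ if the step fails.
The new sum is conditionally Gaussian. If $S_l=M\delta^2{\bf I}+\sum_{k\le l}y_ky_k^{\top}$, its covariance is
\[
C_l=S_l-(1+\kappa^{-2})\sum_{k\le l,\ k\text{ failed}}y_ky_k^{\top}.
\]
Except with probability $M/(R+1)!$, no $T$ consecutive steps contain more than $R$ failures.
As long as this holds, (\ref{lev}) bounds the last sum by $R^{-25}S_l$.
Then $C_l\succeq S_l/2\succeq\kappa^{-2}y_{l+1}y_{l+1}^{\top}$, and the procedure can continue.
Hence $Y$ is within $2Me^{-R}$ of a mixture of Gaussians with covariances $\succeq S_M/2$.
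Translation by $\tau y_l$ moves each of these by at most $|\tau|$ in total variation.
\end{IEEEproof}

\subsection{The filter}
Let $R=\lceil\log^2m\rceil$ and $|\zeta|=1$. The polynomial
\[
q(t)=\Big(R^{-31}\sum_{0\le i<R^{31}}(t/\zeta)^i\Big)^R
\]
has degree at most $s$ and $\sum_i|q_i|=1$.
For $k\ge0$, let $x_h$ be the vector of coefficients of $t^0,\dots,t^{k+s}$ in $t^hq(t)$, regarded as a real vector. Then $x_h=0$ for $h<-s$.

We check that these vectors are predictable. Let $\gamma=1-R^{-28}$ and $f(t)=(1-t)\sum_{0\le i<R^{30}}(\gamma t)^i$. On the unit circle,
\[
|f(t)|\le\frac{2(1+\gamma^{R^{30}})}{1+\gamma}\le1+R^{-28},\qquad|f(t)|\le R^{30}|1-t| .
\]
Put $p(t)=(f(\zeta/t)f(\bar\zeta/t))^R=1+\sum_{j=1}^Tp_jt^{-j}$.
The $p_j$ are real, and $\sum_jp_j^2\le5R^{-27}$ by Parseval's identity.
Since $|q(t)|\le(2R^{-31}/|t-\zeta|)^R$, we have $|pq|\le2(2/R)^R$ on the circle.
Thus $x_h+\sum_jp_jx_{h-j}$ has Euclidean norm at most $2(2/R)^R$.
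With $\delta=e^{-R}$, the Cauchy--Schwarz inequality gives (\ref{lev}) for the $x_h$, with $6R^{-27}$ in place of $R^{-26}$.

Let $w_h$ be the entry at depth $h$. The standard deviations of the $w_h$ are bounded above and below in terms of $\theta$.
Absorbing them into the $x_h$, we can therefore apply Lemma~\ref{lem:smooth} to $X(a)=\sum_{h=-s}^kw_hx_h$.

\subsection{A rank argument}
Let $e^{-\sigma m}=\eta$, so that $e^{\sigma s}\le2$.
For each $a\in{\cal B}$ choose a polynomial as in the definition of ${\cal B}$, and put $N_a=\|P_a\|_\sigma\ge\eta^2$.
The terms of index at least $3m$ contribute at most $\eta^3\le\eta N_a$ to $N_a$.
By Parseval's identity, the sum of the other terms has squared modulus at least $N_a^2/(4m)$ somewhere on $|t|=e^{-\sigma}$.
So there is a $k<6m$ with
\[
|(P_a^2)_k|e^{-\sigma k}\ge N_a^2/(30m^2).
\]
Fix $i_0$ with $|q_{i_0}|\ge1/(s+1)$, which does not depend on $\zeta$. Let $h_0=k-i_0$ and
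\[
\Gamma(a,b)=\frac{e^{-\sigma k}}{N_aN_b}\sum_iq_i(P_aP_b)_{h_0+i}.
\]
Averaging $\zeta^{i_0}\Gamma(a,a)$ over the $(s+1)$th roots of unity $\zeta$ isolates the term $i=i_0$.
So $|\Gamma(a,a)|\ge m^{-4}$ for one of them.
This divides ${\cal B}$ into at most $6m(s+1)$ classes, according to $(k,\zeta)$.

Fix a class, and condition on the entries with depth outside $[-s,k]$. Let $\pi$ be the conditional probability of the class.
Let $Y$ be $X(a)$ plus the Gaussian noise of Lemma~\ref{lem:smooth}.
Let ${\cal U}$ be the set of vectors within $e^{-R/2}$, in every complex coordinate, of $X(a)$ for some $a$ in the class.
Then $\PP(Y\in{\cal U})\ge\pi/2$. By Lemma~\ref{lem:smooth},
\[
\PP(Y+jm^{-30}x_{h_0}\in{\cal U})\ge\pi/2-m^{-14},\qquad1\le j\le m^{15}.
\]
So for some value of $Y$ this event holds for at least $m^{15}\pi/2-m$ indices $j$. For each of them pick a corresponding sequence $a^{(j)}$ in the class.

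Let $a=a^{(j)}$ and $b=a^{(j')}$, with $j\ne j'$. By (\ref{window}),
\[
\Big|\sum_l(P_aP_b)_l\,(X(a)-X(b))_l\Big|=\Big|\sum_iq_i(D_{ab})_i\Big|\le2\eta^7 .
\]
Here $X(a)-X(b)$ is within $2e^{-R/2}$ of $(j-j')m^{-30}x_{h_0}$ in each coordinate. Therefore
\[
|\Gamma(a,b)|\le m^{30}(2\eta^3+4e^{-R/2})\le m^{-6}.
\]
The matrix $(\Gamma(a^{(j)},a^{(j')}))$ has rank at most $k+s+1\le7m$.
Any principal submatrix of size $7m+1$ would be strictly diagonally dominant, so there are at most $7m$ indices.
Hence $\pi\le16m^{-14}$. Summing over the classes proves Lemma~\ref{lem:slow}.

\section{The proof of Lemma~\ref{lem:steep}}\label{app:steep}
In this appendix $C,c_0>0$ depend only on $\theta$, and $\beta=1-\theta$.
For each $a\in{\cal B}$ choose a polynomial as in the definition of ${\cal B}$.

\subsection{A distance between sequences}
Let $\sigma_*=\log(1/\eta)/m$. For $0\le\sigma\le\sigma_*$ we have $\|P_a\|_\sigma\ge\eta^2$, and the largest term in this norm is at least $\eta^2/m$.
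Let $k_a(\sigma)$ be the least index of a largest term.
It is non-increasing in $\sigma$, and at most $M=6m^2$ for $\sigma\ge\sigma_*/(2m)$.

Let $K=\lfloor\log_2m\rfloor-2$, $G=m^3$, and $\sigma_i=2^{i/G}\sigma_0$ for $0\le i\le KG$, where $\sigma_0\in[\sigma_*/m,2\sigma_*/m]$.
Call $a\in{\cal B}$ {\em regular} if $k_a$ is constant on every interval $[\sigma_i-m,\sigma_i+m]$.
Since $k_a$ has at most $M$ jumps in this range and $\sigma_*/m\ge m^{18}$, averaging over $\sigma_0$ shows that we can make the irregular sequences have probability at most $1/m$.
Below, all sequences are regular.

Condition on the entries with depth outside $[-s,2M]$.
Revealing the others in order of decreasing depth defines a binary tree.
A {\em node of depth $h$} fixes all entries of depth greater than $h$. Each of its two children has conditional probability at most $\beta$.

Let $\sigma$ be one of the numbers $\sigma_i$ or $\sigma_i+1$, and put
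\[
\dist_\sigma(a,b)=\frac{\|D_{ab}\|_\sigma}{\|P_a\|_\sigma\|P_b\|_\sigma}.
\]
Let $h$ be the largest depth at which $a$ and $b$ differ.
Each of $P_a$, $P_b$ and $\phi_{ab}$ has a single term carrying all but a fraction $Ce^{-m}$ of its norm. For $\phi_{ab}$ it is the term $t^{-h}$.
Writing $k_a=k_a(\sigma)$, we obtain:
\begin{enumerate}
\item[(a)] $\dist_\sigma(a,b)\le Ce^{\sigma h}$. If $k_a+k_b<h$, then $\dist_\sigma(a,b)\le Ce^{-m}e^{\sigma h}$.
\item[(b)] If $j=k_a+k_b-h\ge0$, then $\dist_\sigma(a,b)\ge c_0e^{\sigma h}$, and the term of index $j$ carries at least half of $\|D_{ab}\|_\sigma$.
In particular $|(D_{ab})_j|\ge c_0\eta^4/2$, so $j>s$ by (\ref{window}).
\item[(c)] $\dist_\sigma(a,b)\le2\,\dist_\sigma(a,c)+2\,\dist_\sigma(c,b)+C\eta$, by (\ref{cocycle}).
\end{enumerate}
The term $C\eta$ is always negligible, since $e^{\sigma(h-1)}\ge\eta^{(s+1)/m}\ge\eta^{1/2}$.

Consider a node of depth $h$ with sequences in both children.
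Sequences in the same child have distance at most $Ce^{\sigma(h-1)}$.
By (a)--(c), the inequality $k_a(\sigma_i)+k_b(\sigma_i)\ge h$ therefore holds either for all pairs $a,b$ from different children, or for none.
In the first case we call the node {\em active at $i$}. We need one more fact.
\begin{enumerate}
\item[(d)] Let the node be active at $i-1$, and fix $b$ in one child.
Among the $a$ in the other child with $k_a(\sigma_{i-1})+k_b(\sigma_{i-1})-h\le\ell$, the number $k_a(\sigma_i)$ takes at most $\ell+C$ values.
\end{enumerate}
To see this, let $j\le\ell$ be the index given by (b) at $\sigma_{i-1}$, and let $\sigma\in\{\sigma_i,\sigma_i+1\}$.
We have $h+j\le2M$ and $\sigma-\sigma_{i-1}\le\sigma/G$. Keeping only the term $j$ of $D_{ab}$ gives
\[
\dist_\sigma(a,b)\ge\tfrac12c_0e^{\sigma h-(\sigma-\sigma_{i-1})(h+j)}\ge e^{\sigma(h-1/2)}.
\]
By (c), $\dist_\sigma(a,b)$ is then independent of $a$ up to a factor $3$.
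On the other hand, the terms of index at most $\ell$ carry at least half of $\|D_{ab}\|_{\sigma_i}$, so
\[
-\ell-C\le\log\frac{\dist_{\sigma_i+1}(a,b)}{\dist_{\sigma_i}(a,b)}-k_a(\sigma_i)-k_b(\sigma_i)\le C.
\]
This proves (d).

\subsection{The dominant index is nearly constant on most octaves}
The {\em octaves} are the $K$ intervals $[\sigma_{gG},\sigma_{(g+1)G}]$.
Let $V_i(a)$ be the number of octaves with $gG\ge i$ on which $k_a$ drops by more than $s/10$.
Put $\lambda=\beta^{-s/22}$, and let $W$ be the maximum of
\[
\E\big[\lambda^{V_i(a)}\,{\bf 1}\{a\text{ regular},\ k_a(\sigma_i)=k\}\ \big|\ \nu\big]
\]
over all $i$, $k$ and all nodes $\nu$ of depth at least $2k$. We claim that $W\le2$.

By averaging we may assume that $\nu$ has depth $2k$. Let ${\cal S}$ be the set of sequences in $\nu$ with $k_a(\sigma_i)=k$.
We follow one path down from $\nu$. After $\ell$ steps it is at a node of depth $h=2k-\ell$, with conditional probability at most $\beta^\ell$.
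\begin{itemize}
\item If ${\cal S}$ meets only one child, move to that child.
\item Stop if the entries are exhausted, or if ${\cal S}$ meets both children and the node is active at all indices from $i$ on.
In both cases $k_a$ drops by at most $\ell$ after $\sigma_i$, for all $a\in{\cal S}$ in the node.
These sequences contribute at most $\beta^\ell\lambda^{10\ell/s}\le1$.
\item Otherwise ${\cal S}$ meets both children, so $\ell>s$ by (b), and there is a first index $i'>i$ at which the node is inactive.
In at least one child, all $a\in{\cal S}$ satisfy $2k_a(\sigma_{i'})<h$. Set such a child aside, and move to the other one.
\end{itemize}
In a child which is set aside, activity at $i'-1$ gives $k_a(\sigma_{i'-1})\ge h-k=k-\ell$.
Hence $V_i\le V_{i'}+10\ell/s+1\le V_{i'}+11\ell/s$.
By (d), $k_a(\sigma_{i'})$ takes at most $\ell+C$ values $k'$ there, and the child has depth at least $2k'$ for each of them. Thus
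\[
W\le1+W\sum_{\ell>s}(\ell+C)\beta^{\ell}\lambda^{11\ell/s}=1+W\sum_{\ell>s}(\ell+C)\beta^{\ell/2}\le1+W/2,
\]
which proves the claim.

There are at most $M+1$ values of $k_a(\sigma_0)$. So the sequences with $V_0>K/\sqrt s$ have probability at most $2(M+1)\beta^{K\sqrt s/22}\le1/m$.
Averaging over the octaves, we find one, say $[\sigma/2,\sigma]$, such that
\begin{equation}\label{flat}
k_a(\sigma/2)\le k_a(\sigma)+s/10
\end{equation}
holds for all regular sequences outside a set of probability $1/m+1/\sqrt s$.

\subsection{Counting the remaining sequences}
Let ${\cal B}'$ be the set of regular sequences satisfying (\ref{flat}), and write $k_a=k_a(\sigma)$.
Let $\nu$ be a node of depth $2k$ containing some $a\in{\cal B}'$ with $k_a=k$.
Let $b$ minimize $k_b$ over ${\cal B}'\cap\nu$, and put $\Delta(\nu)=k-k_b\ge0$.
As $D_{ab}$ is a power series,
\[
\|D_{ab}\|_\sigma\le\|D_{ab}\|_{\sigma/2}\le Ce^{\sigma k}\|P_a\|_{\sigma/2}\|P_b\|_{\sigma/2}.
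\]
By (\ref{flat}), $\|P_a\|_{\sigma/2}\le2e^{\sigma(k_a+s/10)/2}\|P_a\|_\sigma$, and likewise for $b$. Hence
\[
\dist_\sigma(a,b)\le Ce^{\sigma(2k-\Delta(\nu)/2+s/10)} .
\]
Now let $a\ne a'$ be two sequences in ${\cal B}'\cap\nu$ with $k_a=k_{a'}=k$, and let $h\le2k$ be the largest depth at which they differ.
By (b), $h<2k-s$. By (b), (c) and the last bound, $h\le2k-\Delta(\nu)/2+s/10+1$.
All such sequences thus share a long initial path below $\nu$, and
\[
\PP(a\in{\cal B}',\ k_a=k\mid\nu)\le\beta^{\max(s,\,\Delta(\nu)/2-s)}.
\]
Along any path down the tree, $k$ decreases while the minimum of $k_b$ cannot decrease.
So each value of $\Delta$ occurs at most once on the path. Summing over $k$ and averaging over paths gives
\[
\PP({\cal B}')\le\sum_{\Delta\ge0}\beta^{\max(s,\,\Delta/2-s)}\le Cs\beta^s .
\]
Altogether $\PP({\cal B})\le2/m+1/\sqrt s+Cs\beta^s\le2/\sqrt s$.

\section{The proof of Theorem~\ref{thm:adm}}\label{app:drift}
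Suppose the theorem is false. Then there are admissible sequences with $n=n_\nu\to\infty$ and $\PP(\smin({\bf H}_n)\le n^{-\nu})>\varepsilon$.
Take their ultraproduct, with its Loeb probability space $(\Omega,\PP)$~\cite{loeb}.
Call a number {\em moderate} if its modulus is at most $n^j$ for some standard $j$, and {\em negligible} if it is at most $n^{-j}$ for every standard $j$.
The moderate numbers modulo the negligible ones form a field $\K$ of characteristic zero~\cite{robinson}.
By assumption $\smin({\bf H}_n)$ is negligible with probability at least $\varepsilon$. We show that this probability is zero.

For standard $j\ge1$, the {\em $j$th bit} of $\omega\in\Omega$ is the choice between the two values of $a_{2n-1-j}$.
Their difference is an element $\lambda_j\ne0$ of $\K$. Let $F=\mathbb Q(\lambda_1,\lambda_2,\dots)$, a countable field.
Null sets are discarded together with their images under finitely many flips of bits.

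\subsection{The lattice}
Let $O=\K[[t]]$, let $\mathrm{ord}$ be the order at $t=0$, and put
\[
L_s=t^sO\times t^{-s}O,\qquad u(\phi)=\begin{pmatrix}1&0\\ \phi&1\end{pmatrix}.
\]
Consider the internal polynomials $v$ with moderate $\ell^1$ norm and degree at most $n+O(1)$, such that $\cL_a(z^jv)$ is negligible for all $j<n-O(1)$.
To such a $v$ attach
\[
P_v=\sum_iv_{n-1-i}t^i,\qquad R_v=\sum_i\cL_a(z^{n+i}v)t^i
\]
in $\K((t))$, where $i$ runs through the standard integers.
The pairs $(P_v,R_v)$ form a $\K[t^{-1}]$-module $\Lambda=\Lambda(\omega)$, since $z$ acts as $t^{-1}$.
Flipping the $j$th bit replaces $\Lambda$ by $u(\pm\lambda_jt^{-j})\Lambda$.

By Theorem~\ref{thm:tall}, almost surely, for every $r\le n$ with $n-r$ standard there is a standard $s$ such that $\rho(r-s,r)$ is not negligible.
Hence $P_v=0$ forces $v$ to be negligible, and so $R_v=0$.
Also, for $i\ge0$ the coefficient of $t^{i-1}$ in $R_vP_w$ is $\cL_a(z^ivw)$, which is symmetric in $v$ and $w$. Thus
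\begin{equation}\label{det}
P_vR_w-P_wR_v\in t^{-2}\K[t^{-1}].
\end{equation}

We claim that $\smin({\bf H}_{n-s})$ is non-negligible for infinitely many standard $s$.
This is a version of the block structure of the Pad\'e table~\cite{gragg}.
If it fails, then for all large $s$ there is a $v_s$ of norm one with ${\bf H}_{n-s}v_s$ negligible. Its image lies in $L_s$.
The determinant of two consecutive images lies in $t^{-1}O$, so it vanishes by (\ref{det}).
Then $R_{v_s}/P_{v_s}$ does not depend on $s$, and $R_{v_s}\in O$ for large $s$.
This makes $\rho(n-s,n)$ negligible for all large $s$, a contradiction.

If $\smin({\bf H}_m)$ is non-negligible, where $m=n-s$, then $\Lambda\cap L_s=0$.
Let $v$ be monic of degree $m$ with $\cL_a(z^jv)=0$ for $j<m$. Let $w$ have degree less than $m$, with $\cL_a(z^jw)=0$ for $j<m-1$ and $\cL_a(z^{m-1}w)=1$.
Both are moderate, and their images are congruent to $(t^{s-1},0)$ and $(0,t^{-s-1})$ modulo $L_s$.
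Their multiples span a complement of $L_s$. So they form a basis of $\Lambda$, and
\begin{equation}\label{compl}
\Lambda\oplus L_s=\K((t))^2\qquad\text{for infinitely many }s\ge1 .
\end{equation}
By (\ref{det}) this basis has determinant $t^{-2}$.
If $\smin({\bf H}_n)$ is negligible, then $\Lambda\cap O^2\ne0$. It remains to prove that $\Lambda\cap O^2=0$ almost surely.

\subsection{Frames and types}
Fix $k\ge9$. The function $\mu(P,R)=\min(\ord P-k-\frac12,\ord R)$ is bounded above on $\Lambda\setminus\{0\}$.
Two vectors with the same value of $\mu$ have a linear combination with a larger value, so the maximizer is unique up to a scalar.
Normalize it so that $P$ has lowest coefficient $1$.
It is primitive, and it extends uniquely to a basis given by the columns of
\begin{equation}\label{frame}
B=\begin{pmatrix}P&fP\\ gP&fgP+t^{-2}/P\end{pmatrix},\qquad f\in tO .
\end{equation}
The {\em frame} of $\Lambda$ is $x=(P,f,g\bmod O)$. It determines $\Lambda$ up to $u(O)$, and its construction commutes with extension of scalars.
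Write $x=(c,y)$, where $c=(g_{-1},\dots,g_{-k})$ and $y$ lists all other coefficients of $x$.
Let $y^{(m)}$ consist of those with exponent at most $m$.
If $\ord\phi\ge-k$, then $u(\phi)$ preserves $\mu$. So it fixes $y$, and adds $[\phi]=(\phi_{-1},\dots,\phi_{-k})$ to $c$.

The {\em type} of a tuple is its ideal of polynomial relations over $F$.
Only finitely many entries of $(c,y^{(m)})$ are nonzero, so this tuple has countably many possible types.
Types are measurable, since each coefficient of the frame is obtained from the basis $v,w$ above by field operations and tests for zero.

Let $\LL$ be an algebraically closed extension of $\K$ of infinite transcendence degree.
Let $W(\omega)\subset\LL^k$ be the zero set of the ideal of $c$ over $F(y)$.
The translations preserving a variety form an algebraic subgroup of $\LL^k$, which in characteristic zero is a linear subspace. We call it the stabilizer.

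\begin{lemma}\label{lem:drift}
Almost surely the stabilizer of $W$ has dimension at least $k-8$.
\end{lemma}

We first show how this completes the proof. The lemma holds almost surely for all $k$ at once.
Choose $k$ such that (\ref{compl}) holds for nine values of $s$ in $[1,k]$.
The stabilizer contains vectors $[\phi]$ with at least $k-8$ different pole orders. So it contains one with $\ord\phi=-s$ for one of these nine values.

For $\tau\in\LL$, the space $u(-\tau\phi)O^2$ is spanned modulo $t^sO\times O$ by $(t^i,-\tau\phi t^i)$, $0\le i<s$.
Hence $u(\tau\phi)\Lambda\cap O^2=0$ if and only if these $s$ vectors are independent modulo $\Lambda+(t^sO\times O)$, a subspace of codimension $s$.
Their determinant is a polynomial in $\tau$, and its coefficient of $\tau^s$ is nonzero by (\ref{compl}).
So $u(\tau\phi)\Lambda\cap O^2=0$ for some $\tau$.

Apply the same determinant criterion to the lattice with frame $(0,y)$, using an $s\ge k$ which satisfies (\ref{compl}).
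It gives a polynomial over $F(y)$ whose zeros are those $c'$ for which the lattice with frame $(c',y)$ meets $O^2$ nontrivially.
If it vanished at $c$, it would vanish on $W$, and hence at $c+\tau[\phi]$ for all $\tau$. This is false, so $\Lambda\cap O^2=0$.

\subsection{The proof of Lemma~\ref{lem:drift}}

{\em Step 1: an invariant family of varieties.}
Enumerate the finite lists of polynomials over $F$ in the coordinates $c,y$.
The {\em name} of $\omega$ is the first list which, after substituting $y$, generates the ideal of $c$ over $F(y)$.
Let ${\cal A}$ be the $\sigma$-algebra generated by the bits and the type of $y$.
Fix $\pi>0$. Let $N(\omega)$ be the finite set of names with conditional probability at least $\pi$ given ${\cal A}$.
Let ${\cal Z}(\omega)$ be the finite family of varieties they define at $y=y(\omega)$.
Almost surely $W\in{\cal Z}$ for some rational $\pi>0$.
It therefore suffices to show that the intersection $S(\omega)$ of the stabilizers of the members of ${\cal Z}$ has dimension at least $k-8$.
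A translation which permutes ${\cal Z}$ lies in $S$, since a nonzero multiple of it does.

We claim that
\begin{equation}\label{inv}
{\cal Z}(\omega)-c(\omega)\quad\text{is unchanged when finitely many bits are flipped.}
\end{equation}
Let $\omega^*$ be $\omega$ with its first $D$ bits reset to fixed values, and let $(c^*,y^*)$ be its frame.
The matrices $u(\phi)$ commute. So, given these bits, $y^*$ and $c^*-c$ can be computed from the lattice with frame $(0,y)$, and conversely.
Thus $F(y^*)=F(y)$ and $c^*-c\in F(y)^k$.
Given the bits, the types of $y$ and $y^*$ determine each other, and the names then correspond bijectively, through translation by $c^*-c$.
Since $\omega^*$ is independent of the first $D$ bits, ${\cal Z}(\omega)-c(\omega)$ is a function of $\omega^*$ alone. This proves (\ref{inv}).

{\em Step 2: two nearby frames.}
Suppose that $\dim S<k-8$ on a set $\Omega_1$ of positive probability.
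As $N$ is ${\cal A}$-measurable and countably valued, there are $m$ and an event ${\cal K}$, of probability as close to $1$ as we wish, on which
\begin{itemize}
\item $N$ is a fixed function of the first $m$ bits and the type of $y^{(m)}$, and involves no coordinate of $y$ outside $y^{(m)}$,
\item $|\ord P|\le m$ and $\ord g\ge-m$.
\end{itemize}
Averaging over the first $D$ bits gives a reverse martingale in $D$.
By Doob's maximal inequality there is a set $\Omega_2\subset\Omega_1$ of positive probability with the following property.
For $\omega\in\Omega_2$ and every $D$, resampling the first $D$ bits leads outside ${\cal K}$ with probability at most $\theta^4/4$.

Shrink $\Omega_2$, keeping its probability positive, so that $N$, $\ord P$ and the pole order of $g$ are constant on it.
Then take $m'$ very large, and shrink it so that the type of $(c,y^{(m')})$ is constant too.
For each $j$, flipping the $j$th bit of a random point lands in $\Omega_2$ with probability at least $\theta\PP(\Omega_2)$.
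By Fatou's lemma, some point has its $j$th flip $\omega_j$ in $\Omega_2$ for all $j$ in an infinite set $J$ of integers exceeding $m$.
Fix $j_1\in J$, and let $\omega=\omega_{j_1}$, with frame $x$.

We now find $\omega'\in\Omega_2$, differing from $\omega$ in at most two bits, both beyond $m$, together with an $F$-embedding into $\LL$ of the field generated by its frame.
The image $x'$ of that frame will satisfy
\begin{equation}\label{near}
x'\ne x,\qquad(c',y'^{(m')})=(c,y^{(m')}).
\end{equation}
If the frame of some $\omega_j$ has a type different from that of $x$, take $\omega'=\omega_j$, and extend the isomorphism which identifies the tuples $(c,y^{(m')})$.

Otherwise all these frames have the same type.
Take $e$ indices $j\in J\setminus\{j_1\}$, and form the frames with a parameter $k'$ exceeding these indices and $j_1$.
These frames again have the same type, and they have the same $y$.
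Their $c$-parts differ from that of $\omega$ by the $e$ independent vectors $[\pm\lambda_jt^{-j}\pm\lambda_{j_1}t^{-j_1}]$, which therefore stabilize the corresponding variety $W$.
So this variety has dimension at least $e$, and $F(x)$ has transcendence degree at least $e$ over $F$.
As $e$ is arbitrary, $F(x)$ is transcendental over $F(c,y^{(m')})$. Take $\omega'=\omega$, and any embedding which fixes this subfield and is not the identity.

{\em Step 3: the drift.}
Let $B,B'$ be the matrices (\ref{frame}) of $x,x'$, with $g,g'$ represented by their polar parts, and let $\delta=B'B^{-1}$.
Then $\det\delta=1$ and $\delta\equiv{\bf I}\bmod t^M$, where $M$ is as large as we wish by the choice of $m'$.
Let $o_1=\ord(\delta_{11}-\delta_{22})$ and $o_2=\ord\delta_{12}$.
If both were infinite, then $\delta=u(\delta_{21})$, so $B$ and $B'$ would have the same first row, contradicting (\ref{near}).
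Let $D$ be the largest integer with $\min(o_1-D,o_2-2D)\ge-k$.
Let $I$ be the set of $i\le D$ at which the bits of $\omega$ and $\omega'$ agree.

Resample the bits in $I$, using the same new values for $\omega$ and $\omega'$.
Both lattices are multiplied by $u(\phi)$, where $\phi$ is the sum of $\pm\lambda_it^{-i}$ over the flipped bits. We have
\[
u(\phi)\,\delta\,u(-\phi)=u(\psi/\alpha)\begin{pmatrix}\alpha&\delta_{12}\\0&\alpha^{-1}\end{pmatrix},
\]
where
\[
\alpha=\delta_{11}-\delta_{12}\phi,\qquad\psi=\psi(\phi)=\delta_{21}+(\delta_{11}-\delta_{22})\phi-\delta_{12}\phi^2 .
\]
By the choice of $D$, $\ord\psi\ge-k$ and $\ord(\alpha-1)\ge(M-k)/2$.

With probability at least $1-\theta^2/2$, both resampled points lie in ${\cal K}$. Suppose they do.
For $M$ large in terms of $m$ and $k$, the upper triangular factor preserves $\mu$ and the normalization (\ref{frame}), and it changes neither $c$ nor $y^{(m)}$.
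The two new frames thus have the same $y^{(m)}$, and their $c$-parts differ by $[\psi/\alpha]=[\psi]$.
By the definition of ${\cal K}$ they have the same family ${\cal Z}$.
The old frames had the same ${\cal Z}-c$, so by (\ref{inv}) the new ones do too.
Hence translation by $[\psi]$ permutes ${\cal Z}(\omega)-c(\omega)$, and $[\psi]\in S(\omega)$.

The vector $[\psi]$ is a polynomial of degree at most two in the resampled bits.
A nonzero scalar function of this kind is nonzero with probability at least $\theta^2$, as one sees by fixing all bits outside a monomial of top degree.
Applying this to the linear functionals vanishing on $S(\omega)$, we get $[\psi(\phi)]\in S(\omega)$ for {\em every} choice of the bits in $I$.

Finally let $i_0=\max I\ge D-2$.
Choose $\phi_0$ to be either $0$ or the flip of bit $i_0$, so that $E=\delta_{11}-\delta_{22}-2\delta_{12}\phi_0$ has order $\min(o_1,o_2-i_0)$.
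Then $\ord E>0$, and $\ord E-i_0\le-k+5$ by the maximality of $D$.
For $i\in I$ with $i<i_0$, flipping bit $i$ as well changes $\psi(\phi_0)$ by
\[
\pm\lambda_it^{-i}\left(E\mp\delta_{12}\lambda_it^{-i}\right),
\]
which has order exactly $\ord E-i$.
Since $I$ omits at most two indices, at least $k-8$ different negative orders occur.
The corresponding vectors in $S(\omega)$ are independent, contradicting $\omega\in\Omega_1$.
This proves Lemma~\ref{lem:drift}, and with it Theorem~\ref{thm:adm}.

\end{document}
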